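# Bounded unfolding and cost monadic logic are undecidable on the infinite tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cost monadic logic extends monadic second-order logic by positive occurrences of a predicate $|X|\le N$. It can express that a fixed point is reached after boundedly many unfoldings. Its decidability over infinite trees has been the main open problem in the theory of regular cost functions. We show that it is undecidable: boundedness is $\Sigma^0_1$-complete, already for sentences about the unlabelled binary tree, and domination is $\Pi^0_2$-complete. It follows that one cannot decide whether finite unfoldings suffice in the two-way alternation-free $\mu$-calculus with propositional quantifiers. The proof uses parity games whose priorities are written in unary into the branching of the tree. We approximate their winning condition with a single counter, and use their determinacy to compare the degrees of different nodes.

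## 1 Introduction

In Kozen's modal $\mu$-calculus [12], a least fixed point is the limit of a transfinite sequence of approximants. It is natural to ask when a finite approximant would do, so that the recursion can be unfolded away. Otto [15] proved this decidable for the fixed point of a modal formula, and Blumensath, Otto and Weyer [2] treated fixed points of monadic second-order formulas over trees. In both cases the fixed point in question is the outermost operator. This paper concerns fixed points that occur inside other operators.

Without bounds, nested operators are handled by combining positional strategies with finite annotations. Vardi's decision procedure for the two-way $\mu$-calculus [19] works in this way. So does the cyclic proof system of Rooduijn and Venema [17] for its alternation-free fragment, where trace atoms and a focus bit turn proof search into a finite parity game. Kloibhofer and Venema [11] extended that system to the full language. The same method underlies the modern proof of Rabin's theorem [16], so over the binary tree one can add propositional quantifiers and retain decidability. We ask whether any such method can also keep track of a bound on the number of unfoldings.

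The general form of this question is the decidability of Colcombet's *cost monadic logic* [4]. It adds to monadic second-order logic (MSO) the atoms $|X|\le N$, where $N$ is a single numerical parameter and the atoms occur only positively. The logic is decidable over finite words [4], finite trees [7], and trees with countably many branches [9]. Over arbitrary infinite trees, Vanden Boom [18] proved its weak fragment decidable. Blumensath et al. [1] added a bounded fixed point operator to that fragment, using two-way automata.

The full logic over infinite trees drew particular attention after Colcombet and Löding [6] reduced the Mostowski index problem to a boundedness question. They conjectured a finite-memory determinacy theorem that would give decidability (see [5]). Fijalkow, Horn, Kuperberg and Skrzypczak [9] refuted that conjecture for general arenas. They left decidability unresolved, and describe it as the major open problem of the theory.

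We settle the problem negatively. No algorithm decides whether a sentence of cost monadic logic holds in the binary tree for some value of $N$. The same is true for the quantified two-way alternation-free $\mu$-calculus, when $N$ bounds the unfoldings of one very simple fixed point.

The closest earlier result is the undecidability of MSO+U, due to Bojańczyk, Parys and Toruńczyk [3]. We take from it the plan of making the logic compare the sizes of bounded blocks and then encoding a counter machine. Their comparison takes place on $\omega$-words and uses boundedness in both polarities. Cost monadic logic is decidable on $\omega$-words, so a different mechanism is needed.

Our mechanism is a parity game in which the priority of an edge is its place among its siblings. MSO cannot compare priorities at different nodes, so we replace "the strategy is winning" by a condition that uses only local comparisons and one counter. If all nodes have the same degree, every winning strategy meets this condition, and by determinacy some strategy does. On certain trees with unequal degrees, a suitable restriction of the moves makes every strategy of either player fail it. The restriction uses nested budgets, in the style of Kirsten's hierarchical counters [10] and the multi-level games of [9].

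Section 2 defines the logics. Section 3 introduces the game and the condition on strategies, and Section 4 shows that this condition detects unequal degrees. The reduction is given in Section 5, and Section 6 concludes. The two combinatorial proofs are written out in Appendix B.

## 2 Cost monadic logic and bounded unfolding

Let $\mathbb T$ be the set $\{0,1\}^*$ with its two successor relations. A *cost formula* is an MSO formula in negation normal form that may also contain unnegated atoms $|X|\le N$. The symbol $N$ is never quantified.

Substituting $m\in\mathbb N$ for $N$ in $\varphi(\vec X,N)$ gives a property $\varphi(\vec X,m)$ that is effectively expressible in MSO. By positivity, $\varphi(\vec X,m)$ implies $\varphi(\vec X,m+1)$. The free variables $\vec X$ play the role of a labelling of the tree.

**Definition 1.** A cost formula $\varphi$ is *bounded* if $\mathbb T\models\forall\vec X\,\varphi(\vec X,m)$ for some $m$. It is *dominated* by $\psi$ if for every $n$ there is an $m$ with
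$$\mathbb T\models\forall \vec X\,\bigl(\psi(\vec X,n)\to\varphi(\vec X,m)\bigr).$$

These are the standard decision problems for the logic. The MSO theory of $\mathbb T$ is decidable [16], so boundedness is in $\Sigma^0_1$ and domination is in $\Pi^0_2$.

We use the two-way alternation-free $\mu$-calculus as defined in [17]. Formulas are in negation normal form, and no free occurrence of $x$ in the body of $\eta x\,\alpha$ lies under a fixed point operator of the opposite kind. We interpret them in $\mathbb T$, with actions $0,1$ and converses $\breve0,\breve1$. Write $\langle\uparrow\rangle\alpha$ for $\langle\breve0\rangle\alpha\lor\langle\breve1\rangle\alpha$ and $\mathsf{root}$ for $[\breve0]\bot\land[\breve1]\bot$. The only fixed point whose unfoldings we count is the outer one in
$$\kappa(p):=\mu z\,\mu y\,\bigl(\mathsf{root}\lor(\overline p\land\langle\uparrow\rangle y)\lor(p\land\langle\uparrow\rangle z)\bigr).$$
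Let $\kappa^0(p):=\bot$, and obtain $\kappa^{m+1}(p)$ by substituting $\kappa^m(p)$ for $z$ in the body of $\kappa(p)$. Then $\kappa^{m+1}(p)$ holds at a node $u$ iff at most $m$ nonempty prefixes of $u$ satisfy $p$.

A *quantified sentence* is an expression $\xi=Q_1p_1\cdots Q_kp_k\,\alpha$, where $\alpha$ is alternation free and the quantifiers bind all its propositional variables. The quantifiers range over subsets of $\mathbb T$, and $\alpha$ is evaluated at the root. We write $\xi^m$ for the result of replacing each subformula $\kappa(p)$ by $\kappa^m(p)$. Clearly $\xi^m$ implies $\xi$.

**Definition 2.** The *unfolding problem* asks, given a true quantified sentence $\xi$, whether $\xi^m$ is true for some $m$.

## 3 The exit game

### 3.1 Boards

**Definition 3.** A *board* is a rooted ordered tree in which every node $x$ has an even *size* $n(x)\ge2$ and exactly $2n(x)+1$ outgoing edges. In order, these edges are called
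$$\text{claim }1,\ \text{gift }1,\ \text{claim }2,\ \text{gift }2,\ \dots,\ \text{claim }n(x),\ \text{gift }n(x),\ \text{pass}.$$
Claim $i$ and gift $i$ are *exits* of *priority* $i$. The pass has priority $\infty$.

There are two players, $\exists$ and $\forall$. Even numbers *favour* $\exists$ and odd numbers favour $\forall$. Claim $i$ is *owned* by the player whom $i$ favours, and gift $i$ is owned by the other player.

Let $D$ be a set of claim edges, which we call *closed*. All other exits are *open*. The *exit game* for $D$ starts at the root. At each node the open exits are offered, in order, to their owners. The match follows the first exit that is accepted, and follows the pass if all are declined. The resulting branch is won by the player favoured by the least finite priority occurring infinitely often. If there is no such priority, $\exists$ wins.

A *strategy* for a player $P$ is a map $s$ assigning to each node either an open exit owned by $P$ or the pass. It names the first exit that $P$ would accept, if there is one. The edges *allowed* by $s$ at $x$ are $s(x)$ and the opponent's open exits that precede $s(x)$. Let $T_s$ be the set of nodes reachable from the root along allowed edges. The strategy is *winning* if $P$ wins every infinite branch of $T_s$.

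If all nodes have the same size, then one of the players has a winning strategy (see Appendix A).

### 3.2 Audits

Fix $D$, a player $P$ and a strategy $s$ for $P$. A *level* is a positive integer that favours the opponent of $P$. We write $\mathrm{top}(x)$ for the unique level in $\{n(x),n(x)+1\}$.

To show that $s$ is losing, one would like to fix a level $i$ and exhibit a path in $T_s$ that sees $i$ infinitely often and sees nothing smaller. A monadic quantifier can choose a level $\lambda(x)$ at every node, but MSO cannot require that $\lambda$ be constant. We compensate by demanding two further edges at each node. One is for a sceptic who thinks that $\lambda(x)$ is too large, and the other for a sceptic who thinks it is too small.

**Definition 4.** An *audit* of $s$ consists of an *initial node* $x_0\in T_s$, a set $A\subseteq T_s$ of *active* nodes and, for each $x\in A$, a level $\lambda(x)\le\mathrm{top}(x)$ and the following *links* starting at $x$.

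1. If $\lambda(x)>1$, a *reset*. This is the edge gift $\lambda(x)-1$.
2. If $\lambda(x)<\mathrm{top}(x)$, a *probe*. This is the edge claim $\lambda(x)$.
3. One further link, which is either a step or a jump.
   - A *step* is a single edge of priority at least $\lambda(x)$.
   - A *jump* is the pass to a node $z$, followed by claim $j$ at $z$ for some level $j<\mathrm{top}(z)$. A jump is permitted only if $\lambda(x)=\mathrm{top}(x)$.

All edges in these links must be allowed by $s$. A step from $x$ is *idle* if its priority exceeds $\lambda(x)$. We require that there be no infinite sequence of consecutive idle steps.

An audit offers no links at inactive nodes. We measure how cheaply such a node can be reached.

**Definition 5.** A *trail* is a sequence of consecutive links, each recorded with its kind, that starts at $x_0$. An *escape* is a finite, possibly empty, trail ending in an inactive node. The *cost* of a finite trail is the number of probes and jumps after its last reset, or in the whole trail if it has no reset.

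**Definition 6.** A board is *$m$-balanced* if for every set $D$ of claim edges there are a player $P$ and a strategy $s$ for $P$ such that every audit of $s$ has an escape of cost at most $m$.

None of these definitions compares priorities at two different nodes. This is the reason for the next lemma.

**Lemma 1.** *There is a cost sentence $\mathsf{Bal}(N)$, in the language with the child relation and the sibling order, such that a board satisfies $\mathsf{Bal}(m)$ iff it is $m$-balanced.*

*Proof.* Identify each edge with the node it enters. The pass is the last edge among its siblings. The place of any other edge modulo $4$ determines whether it is a claim or a gift, and who owns it. Two distinct exits at one node have the same priority iff they are a claim and its next sibling. Hence priorities at one node can be compared in MSO. The objects $D$ and $s$ are sets of edges, and the allowed edges and $T_s$ are definable from them. The choice of $P$ is a disjunction.

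We code $\lambda$ by marking, at each active $x$, the edge claim $\lambda(x)$, or the pass if $\lambda(x)=n(x)+1$. The reset is the sibling just before the marked edge. We have $\lambda(x)=\mathrm{top}(x)$ iff the marked edge is the pass or the last claim. A claim at $z$ whose priority $j$ is a level satisfies $j<\mathrm{top}(z)$ iff it is not the last claim at $z$. Steps and jumps are coded by two sets of end nodes, since their starting nodes are then the parents and the grandparents, respectively. The absence of an infinite sequence of idle steps is expressible in MSO. So being an audit is an MSO property of a tuple of sets.

A trail moves away from the root, so it is coded by four sets, holding the end nodes of its links of each kind. Being an escape is an MSO property of these sets. The set $X$ of end nodes of the probes and jumps after the last reset is definable from them, and the cost is $|X|$. Writing out Definition 6 therefore uses one cardinality atom, and it occurs positively. ∎

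**Example 1.** Let $K\ge1$, and close claim $i$ whenever it has been taken $K$ times since the last edge of priority below $i$. Let $P=\exists$, and let $s$ always pass.

Suppose first that all nodes have size $2$. Start an audit at the root, and make active those nodes of $T_s$ where claim $1$ is open. Give each of them the level $3$, the reset gift $2$, and the jump through claim $1$. A reset does not replenish claim $1$, so alternating jumps and resets gives an escape of cost $1$.

Now give size $4$ to the nodes entered by a pass. The corresponding audit on the nodes of size $2$ may jump through claim $3$, which every reset does replenish. All its escapes have cost $K$.

## 4 Uniform and skew boards

Let $n\ge2$ be even. A board is *$n$-uniform* if all its nodes have size $n$. It is *$n$-skew* if the nodes entered by a pass have size greater than $n$, and all other nodes, including the root, have size $n$.

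### 4.1 Uniform boards

On a uniform board we let $P$ be the winner of the exit game and $s$ a winning strategy. Given an audit, we follow its links while holding a level $l$ of our own, initially the top level. If the audit names a larger level, we take the reset and return $l$ to the top. If it names a smaller one, we take the probe and adopt that level. If it agrees with us, we take the step or the jump.

Every probe and every jump lowers $l$, so the cost stays below $n$. If the trail were infinite, it would be a branch of $T_s$ lost by $P$. This gives the following result, proved in Appendix B.

**Proposition 1.** *Every $n$-uniform board is $n$-balanced.*

### 4.2 Skew boards

On a skew board a jump need not lower the level, as Example 1 shows. We close claims as in that example, with budget $m+1$. The difficulty is that $P$ may take an early exit and so prevent the pass that a jump needs.

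We remove the exits of $P$ one priority at a time. A claim of $P$ can be removed by moving to a part of $T_s$ where $P$ no longer uses it, since its budget is finite. A gift of $P$ is either avoidable in the same way, or remains reachable from everywhere. In the second case it yields an audit at that gift's level, and all escapes from this audit are expensive. If that never happens, we reach the top level and can jump. The argument applies to both players. Its details are also in Appendix B.

**Proposition 2.** *An $n$-skew board is not $m$-balanced for any $m$.*

## 5 Undecidability

### 5.1 Counter machines

Let $\mathcal M$ be a deterministic machine with counters $1,\dots,r$. Each non-halting state carries one instruction. It either increments a counter, or tests a counter for zero and decrements it if it is nonzero. The input is the initial value of the first counter, and the other counters start at zero. These machines effectively simulate Turing machines [13]. Hence halting on input $0$ is $\Sigma^0_1$-complete, and halting on all inputs is $\Pi^0_2$-complete.

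A *configuration word* has the form
$$q\,a_1^{c_1}b_1^{d_1}\cdots a_r^{c_r}b_r^{d_r}\qquad(c_j\ge0,\ d_j\ge1).$$
It represents the state $q$ with counter values $c_1,\dots,c_r$. A *candidate* is a nonempty concatenation of configuration words such that:

- the first has the initial state and $c_2=\dots=c_r=0$;
- the last, and only the last, has the halting state;
- each later state is the one prescribed by the preceding configuration;
- a counter that has just been incremented is nonzero.

The *input* of a candidate is its first value $c_1$. Since the next state depends only on the current state and on which counters are zero, the candidates form a regular language.

For each configuration word $C$ in a candidate and each counter $j$, we call the following sets of positions *rows*.

1. The $a_j$- and $b_j$-positions of $C$.
2. If $C$ is followed by $C'$, the $b_j$-positions of $C$ together with the $a_j$-positions of $C'$. If $C$ increments counter $j$, we omit the first of these $a_j$-positions. If $C$ decrements it, we add the position of the state of $C$.

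Rows are nonempty, and being a row is definable in MSO.

**Lemma 2.** *If all rows of a candidate have equal cardinality, then $\mathcal M$ halts on its input. Conversely, if $\mathcal M$ halts on $k$, then for all sufficiently large $h$ there is a candidate with input $k$ whose rows all have cardinality $h$.*

*Proof.* Let $\delta\in\{-1,0,1\}$ be the change that $C$ prescribes for counter $j$. The two rows above have cardinalities $c_j+d_j$ and $d_j+c'_j-\delta$. These are equal iff $c'_j=c_j+\delta$, which proves the first statement. For the second, take $h$ above all counter values in the run and put $d_j=h-c_j$ throughout. ∎

### 5.2 The reduction

A *hub* is a node of $\mathbb T$ that is the root or ends in $0$. For $k\ge0$, *port $k$* of a hub $x$ is the hub $x1^k0$. We say that $v$ *extends* $u$ if $u$ is a prefix of $v$, allowing equality.

A *filling* assigns a candidate $w_x$ to every hub $x$. We code it by writing the $p$-th letter of $w_x$ at the node $x1^{4p}$, for $p\ge1$. The ports $4p-3,\dots,4p$ of $x$ *belong* to position $p$.

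**Definition 7.** A *selection* in a filling consists of a set $B$ of hubs with a least element in the prefix order, and a row $Z_x$ of $w_x$ for each $x\in B$. For every $x\in B$ and every port $u$ of $x$ we require:

- if $u$ is port $0$ or belongs to a position in $Z_x$, then the elements of $B$ extending $u$ have a least element;
- otherwise no element of $B$ extends $u$.

Under the prefix order $B$ is a tree, in which $x$ has $4|Z_x|+1$ children. Order these children by port number, except that the one extending port $0$ comes last. This makes $B$ a board with $n(x)=2|Z_x|$.

Fillings and selections are MSO-definable, and so are the child relation and sibling order of this board. By Lemma 1 we can therefore compute a cost formula $\varphi_{\mathcal M}(I,N)$ stating that there is a filling such that:

1. $I$ is the set of nodes carrying the letters $a_1$ of the first configurations of the words $w_x$;
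2. every $w_x$ has length at most $N$;
3. the board of every selection satisfies $\mathsf{Bal}(N)$.

For a family $\vec k=(k_x)_x$ of numbers indexed by the hubs, put
$$I_{\vec k}:=\{x1^{4p}\mid x\text{ a hub},\ 2\le p\le k_x+1\}.$$
For $I=I_{\vec k}$, condition 1 says that each $w_x$ has input $k_x$.

**Lemma 3.**

*(a) If $\mathcal M$ halts on $0,\dots,n$, then there is an $m$ such that $\varphi_{\mathcal M}(I_{\vec k},m)$ holds whenever all $k_x\le n$.*

*(b) If $\mathcal M$ does not halt on $k$, and $k_x=k$ for all $x$, then $\varphi_{\mathcal M}(I_{\vec k},m)$ fails for every $m$.*

*Proof.* (a) By Lemma 2 there is one number $h$ for which each input $k\le n$ has a candidate with all rows of cardinality $h$. Use these candidates in the filling. Every selection then gives a $2h$-uniform board, which is $2h$-balanced by Proposition 1. So any $m$ works that is at least $2h$ and at least the length of each of these $n+1$ candidates.

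(b) Consider a filling satisfying conditions 1 and 2 with bound $m$. By Lemma 2, each $w_x$ has two rows of different cardinality. Colour $x$ by the least cardinality of a row of $w_x$. The colours lie in $\{1,\dots,m\}$.

There are a colour $c$ and a hub $y$ such that every hub extending $y$ is extended by a hub of colour $c$. Otherwise we could go through the colours in turn, each time moving to an extension that has no extension of that colour. The hub reached at the end would have no colour.

We now build a selection recursively from hubs of colour $c$. Its least element is any such hub extending $y$. Suppose $x$ has been chosen. If it was chosen for a port $0$, let $Z_x$ be a row of cardinality greater than $c$. Otherwise let $Z_x$ have cardinality $c$. For port $0$ of $x$, and for each port belonging to a position in $Z_x$, choose one hub of colour $c$ extending that port.

The board of this selection is $2c$-skew. By Proposition 2 it is not $m$-balanced, so condition 3 fails. ∎

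**Theorem 1.** *For cost monadic logic over the infinite binary tree, boundedness is $\Sigma^0_1$-complete, even for sentences, and domination is $\Pi^0_2$-complete.*

*Proof.* The upper bounds were noted in Section 2. If all $k_x$ are $0$, then $I_{\vec k}=\emptyset$. By Lemma 3, the sentence $\varphi_{\mathcal M}(\emptyset,N)$ is therefore bounded iff $\mathcal M$ halts on input $0$.

Let $\psi(I,N)$ be a cost formula stating that $I=I_{\vec k}$ for some family with all $k_x\le N$. By Lemma 3, $\varphi_{\mathcal M}$ is dominated by $\psi$ iff $\mathcal M$ halts on all inputs. ∎

**Corollary 1.** *The unfolding problem for the quantified two-way alternation-free $\mu$-calculus is undecidable. Its negative instances are not recursively enumerable.*

*Proof.* For a formula $\alpha$ not containing $v$, let $\mathsf G\alpha:=\nu v\,(\alpha\land[0]v\land[1]v)$. At the root this says that $\alpha$ holds everywhere.

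The two cardinality atoms in $\varphi_{\mathcal M}(\emptyset,N)$ count the nodes carrying one word $w_x$, and certain end nodes of links on one trail. Both sets are finite chains in $\mathbb T$ that omit the root. For such a set $X$ we have $|X|\le m$ iff $\mathsf G\kappa^{m+1}(X)$ holds at the root. Replace both atoms by $\mathsf G\kappa(X)$.

Eliminate first-order variables in the usual way, so that the remaining atoms are $X\subseteq Y$ and "some node of $X$ has its $i$-successor in $Y$". The first is expressed by $\mathsf G(\overline X\lor Y)$, and the second by the negation of $\mathsf G(\overline X\lor[i]\overline Y)$. All these formulas are alternation free. Passing to prenex form gives a quantified sentence $\xi$ such that $\xi^{m+1}$ is equivalent to $\varphi_{\mathcal M}(\emptyset,m)$.

Thus $\mathcal M$ diverges on $0$ iff $\xi$ is either false or a negative instance of the unfolding problem. The truth of $\xi$ is decidable by Rabin's theorem, and divergence is not recursively enumerable. ∎

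## 6 Conclusion

Rabin's theorem does not extend to cost monadic logic. In particular, over infinite trees this logic has no effective, boundedness-preserving translation into any model of automata with decidable boundedness. Moreover, no proof system with finite, checkable proofs, cyclic or otherwise, derives exactly the true statements that a quantified sentence has no true finite unfolding.

Our formula alternates quantifiers over fillings, selections, strategies, audits and escapes. The argument therefore does not apply to the boundedness of a single cost automaton, or to the $\mu$-calculus without propositional quantifiers. It would be interesting to determine the least number of alternations above the cardinality atoms that gives undecidability.

A related question is whether domination is decidable for the quantifier-free two-way $\mu$-calculus with bounded fixed points and arbitrary alternation. If it is, one could look for a cyclic proof system for it based on the trace atoms of [17].

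## A Parity games

A *parity game* is a directed graph without dead ends whose vertices are divided between $\exists$ and $\forall$, and whose edges carry priorities from a finite set of natural numbers. The owner of the current vertex chooses the next edge. An infinite match is won by $\exists$ iff the least priority occurring infinitely often is even.

**Theorem 2** ([8, 14]). *From each vertex of a parity game, one of the players has a positional winning strategy.*

The exit game on an $n$-uniform board is such a game. Its vertices are the pairs $(x,e)$, where $e$ is an open exit or the pass at $x$. If $e$ is an exit, its owner either accepts and moves to the first pair at the end node of $e$, or declines and moves to the next pair at $x$. At a pass only the first kind of move is available. Accepting an exit carries the priority of that exit, and all other moves carry the even priority $n+2$.

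Given a positional winning strategy for $P$, let $s(x)$ be the first exit at $x$ that it accepts, or the pass if it accepts none. Every infinite branch of $T_s$ comes from a match that follows this strategy. So $s$ is winning in the sense of Section 3.1.

## References

1. Blumensath, A., Colcombet, T., Kuperberg, D., Parys, P., Vanden Boom, M.: Two-way cost automata and cost logics over infinite trees. In: CSL-LICS (2014)
2. Blumensath, A., Otto, M., Weyer, M.: Decidability results for the boundedness problem. Log. Methods Comput. Sci. 10(3) (2014)
3. Bojańczyk, M., Parys, P., Toruńczyk, S.: The MSO+U theory of $(\mathbb N,<)$ is undecidable. In: STACS (2016)
4. Colcombet, T.: Regular cost functions, part I: logic and algebra over words. Log. Methods Comput. Sci. 9(3) (2013)
5. Colcombet, T.: Fonctions régulières de coût. Habilitation thesis, Université Paris Diderot (2013)
6. Colcombet, T., Löding, C.: The non-deterministic Mostowski hierarchy and distance-parity automata. In: ICALP (2008)
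7. Colcombet, T., Löding, C.: Regular cost functions over finite trees. In: LICS (2010)
8. Emerson, E.A., Jutla, C.S.: Tree automata, mu-calculus and determinacy. In: FOCS (1991)
9. Fijalkow, N., Horn, F., Kuperberg, D., Skrzypczak, M.: Trading bounds for memory in games with counters. In: ICALP (2015). arXiv:1709.03121
10. Kirsten, D.: Distance desert automata and the star height problem. RAIRO Theor. Inform. Appl. 39(3) (2005)
11. Kloibhofer, J., Venema, Y.: Interpolation for the two-way modal $\mu$-calculus. In: LICS (2025). arXiv:2505.12899
12. Kozen, D.: Results on the propositional $\mu$-calculus. Theor. Comput. Sci. 27 (1983)
13. Minsky, M.: Computation: Finite and Infinite Machines. Prentice-Hall (1967)
14. Mostowski, A.W.: Games with forbidden positions. Technical Report 78, University of Gdańsk (1991)
15. Otto, M.: Eliminating recursion in the $\mu$-calculus. In: STACS (1999)
16. Rabin, M.O.: Decidability of second-order theories and automata on infinite trees. Trans. Amer. Math. Soc. 141 (1969)
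17. Rooduijn, J., Venema, Y.: Focus-style proofs for the two-way alternation-free $\mu$-calculus. In: WoLLIC (2023)
18. Vanden Boom, M.: Weak cost monadic logic over infinite trees. In: MFCS (2011)
19. Vardi, M.Y.: Reasoning about the past with two-way automata. In: ICALP (1998)

## B Proofs

*Proof of Proposition 1.* Let the board be $n$-uniform and let $D$ be arbitrary. By Appendix A, some player $P$ has a winning strategy $s$. All nodes have the same top level, which we call $t$. Fix an audit of $s$.

We construct a trail while maintaining a level $l\le t$, initially $t$. At an inactive node we stop. At an active node $x$ we proceed as follows.

- If $l<\lambda(x)$, then $\lambda(x)>1$, so there is a reset. We take it and put $l:=t$.
- If $l>\lambda(x)$, then $\lambda(x)<t$, so there is a probe. We take it and put $l:=\lambda(x)$.
- If $l=\lambda(x)$ and $x$ has a step, we take it and leave $l$ unchanged.
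- If $l=\lambda(x)$ and $x$ has a jump ending in claim $j$, we take it and put $l:=j$. In this case $l$ was equal to $t$, and $j<t$ by uniformity.

Every probe or jump strictly decreases $l$, and only resets increase it. Since $1\le l\le n+1$, every finite initial part of the trail has cost at most $n$. It remains to show that the trail is finite, for then it is an escape.

Suppose it is infinite. It starts in $T_s$ and uses allowed edges, so it is a final part of a branch of $T_s$. We show that $P$ loses this branch.

First suppose that there are finitely many resets. Then $l$ is eventually constant, and eventually all links are steps from nodes $x$ with $\lambda(x)=l$. These steps have priority at least $l$. Infinitely many of them are not idle, and so have priority exactly $l$. The least priority occurring infinitely often is therefore the level $l$.

Now suppose that there are infinitely many resets. Cut the trail into segments, each ending with its only reset. Consider one segment. Let $x$ be the node where its reset starts, and let $l^*$ be the value of $l$ at $x$. The segment begins with $l=t$, and $l^*<\lambda(x)\le t$. So the segment contains a probe or a jump, and the last of these ends in claim $l^*$.

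No edge of the segment has priority below $l^*$:

- each probe or jump ends in a claim whose priority is the new value of $l$, which is at least $l^*$;
- the pass in a jump has priority $\infty$;
- each step has priority at least the current value of $l$;
- the reset has priority $\lambda(x)-1\ge l^*$.

Hence the least priority in each segment is a level. There are only finitely many priorities, so the least one occurring infinitely often is the least priority of some segment. It is therefore a level.

In both cases the opponent of $P$ wins a branch of $T_s$, contradicting the choice of $s$. ∎

*Proof of Proposition 2.* Let the board be $n$-skew and let $m\in\mathbb N$. For a node $x$ and $i\ge1$, consider the part of the path from the root to $x$ that follows the last edge of priority below $i$. If there is no such edge, take the whole path. Let $c_i(x)$ be the number of edges claim $i$ in this part.

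Let $D$ contain claim $i$ at $x$ exactly when $c_i(x)>m$. Fix either player $P$ and any strategy $s$ for $P$. Closed claims are never allowed, so $c_i\le m+1$ on $T_s$. We shall construct an audit of $s$ all of whose escapes have cost greater than $m$.

For a level $i$, call a nonempty set $R\subseteq T_s$ an *$i$-zone* if:

- every allowed edge of priority at least $i-1$ that starts in $R$ ends in $R$;
- $s(x)$ has priority at least $i$ for all $x\in R$.

**Claim.** Let $j\ge1$ favour $P$. Suppose $Q\subseteq T_s$ is nonempty and closed under allowed edges of priority at least $j$, and that $s(x)$ has priority at least $j$ for all $x\in Q$. Then there is a $(j+1)$-zone.

To see this, let $R$ be the set of nodes of $Q$ where $c_j$ attains its maximum over $Q$. The value $c_j$ does not decrease along edges of priority at least $j$, so $R$ is closed under allowed edges of that kind. Suppose $s(x)$ had priority $j$ for some $x\in R$. Since $P$ owns $s(x)$ and $j$ favours $P$, this edge would be claim $j$. It would lead to a node of $Q$ with a larger value of $c_j$, which is impossible. This proves the claim.

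If the least level is $1$, then $T_s$ is a $1$-zone. If it is $2$, the claim with $j=1$ and $Q=T_s$ gives a $2$-zone. Let $t\ge2$ be the level in $\{n,n+1\}$, and let $i$ be the greatest level $i\le t$ for which an $i$-zone exists. Fix such a zone $R$, taking $R=T_s$ if $i=1$.

We record two facts about a node $x\in R$.

**(F1)** If $i>1$, then gift $i-1$ is allowed at $x$. It leads to a node $y\in R$ of size $n$ with $c_i(y)=0$.

This edge exists because $i-1\le n\le n(x)$. It is owned by the opponent because $i-1$ favours $P$. It is open because it is a gift, and it precedes $s(x)$ because $s(x)$ has priority at least $i$.

**(F2)** If $i\le n(x)$ and $c_i(x)\le m$, then claim $i$ is allowed at $x$. It leads to a node $y\in R$ of size $n$ with $c_i(y)=c_i(x)+1$.

This edge is open and is owned by the opponent, so it differs from $s(x)$. It is the first edge at $x$ of priority at least $i$, so it precedes $s(x)$.

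As initial node we choose some $x_0\in R$ of size $n$ with $c_i(x_0)=0$. If $i=1$, the root will do. Otherwise (F1) provides such a node. We put $\lambda(x):=i$ at all active nodes, which will lie in $R$. The resets are then allowed by (F1). The rest of the audit depends on whether $i<t$.

*Case $i<t$.* Here $i+2\le t$, so $i\le n-1$, and $i<\mathrm{top}(x)$ for every node $x$.

From each $x\in R$ there is a possibly empty path of allowed edges of priority greater than $i$ to a node $z$ where $s(z)$ has priority $i$. For suppose not, and let $Q\subseteq R$ be the set of nodes reachable from $x$ by allowed edges of priority greater than $i$. Then $Q$ satisfies the hypotheses of the claim for $j=i+1$. This gives an $(i+2)$-zone, contrary to the choice of $i$. Let $d(x)$ be the least length of such a path from $x$.

The active nodes are the $x\in R$ with $c_i(x)\le m$. Their probes are allowed by (F2). If $d(x)=0$, the step at $x$ is $s(x)$. This edge is gift $i$, since it has priority $i$ and is owned by $P$. If $d(x)>0$, the step is the first edge of a shortest path as above. Every idle step decreases $d$, so there is no infinite sequence of idle steps. We have thus defined an audit.

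*Case $i=t$.* The active nodes are the $x\in R$ of size $n$ with $c_i(x)\le m$. They satisfy $\lambda(x)=\mathrm{top}(x)$, so they have no probes. Let $x$ be active.

If $s(x)$ is an exit, its priority lies between $t$ and $n$. Then $t=n$ and $s(x)$ is gift $i$. We take this edge as the step at $x$. It is not idle, and it ends in a node of $R$ of size $n$.

If $s(x)$ is the pass, it leads to a node $z\in R$ with $c_i(z)=c_i(x)\le m$. The board is skew and sizes are even, so
$$i\le n+1<n+2\le n(z)\le\mathrm{top}(z).$$
By (F2), claim $i$ is allowed at $z$. The pass followed by this claim is therefore a permitted jump, and we take it as the link at $x$. There are no idle steps, so we have again defined an audit.

In both cases every link ends in $R$, and in the second case it ends in a node of size $n$. A reset sets $c_i$ to $0$, a probe or jump increases it by $1$, and a step leaves it unchanged. Since $c_i(x_0)=0$, the cost of a finite trail ending in $y$ is exactly $c_i(y)$. Such a node $y$ is inactive only if $c_i(y)>m$. So every escape has cost greater than $m$.

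As $P$ and $s$ were arbitrary, the board is not $m$-balanced. ∎
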